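\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=27mm]{geometry}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\one}{\mathbf 1}
\newcommand{\bd}{\mathbf d}
\newcommand{\bh}{\mathbf h}
\newcommand{\bq}{\mathbf q}
\newcommand{\bw}{\mathbf w}
\newcommand{\vep}{\varepsilon}
\newcommand{\head}[1]{\bigskip\begin{flushleft}\textbf{#1}\end{flushleft}}
\newcommand{\pf}{\emph{Proof.} }
\newenvironment{stm}[1]{\par\medskip\textbf{#1.} \itshape}{\par\medskip}
\begin{document}

\begin{center}
\textbf{On Karatsuba's Divisor Problem with Three or More Shifts}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\textbf{Abstract.} Let each of $f_1,\dots,f_k$ be a real power of $\tau(n)$ or a generalized divisor function of positive order. We prove the conjectured asymptotic formula for $\sum_{n\le x}f_1(n+h_1)\cdots f_k(n+h_k)$ with distinct shifts in $[0,x]$, where $h_1,h_2$ are arbitrary and each further shift has to avoid only $(\ln x)^{O(1)}$ values.

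\head{1. Introduction}

In 2004 Karatsuba asked for the mean value of $\tau(n)/\tau(n+1)$. Korolev \cite{Ko} answered him by proving
\[
\sum_{n\le x}\frac{\tau(n)}{\tau(n+a)}=K(a)\,x\sqrt{\ln x}+O(x\ln\ln x);
\]
see \cite{DT} for full expansions of such sums. The formula says that the numbers of divisors of two nearby integers are independent, apart from local factors. One would like to know this for any number of integers.

Call $f$ a \emph{divisor function of order} $\kappa>0$ if it is multiplicative, $f(p)=\kappa$ at all primes, and $0<f(n)\le\tau(n)^C$ for some $C$. Examples are $\tau_\kappa$, $1/\tau_m$, and $\tau^\alpha$ with $\alpha$ real. Let $f_1,\dots,f_k$ have orders $\kappa_1,\dots,\kappa_k$, and put
\[
S(x;\bh)=\sum_{n\le x}f_1(n+h_1)\cdots f_k(n+h_k),\qquad \Theta=\sum_{i=1}^k(\kappa_i-1).
\]
The mean of $f_i$ has order $(\ln x)^{\kappa_i-1}$. For distinct $h_i$, independence predicts that $S(x;\bh)$ is asymptotic to
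\[
M(x;\bh)=\frac{\Sg(\bh)\,x(\ln x)^{\Theta}}{\Gamma(\kappa_1)\cdots\Gamma(\kappa_k)},
\]
where
\[
\Sg(\bh)=\prod_p\Bigl(1-\frac1p\Bigr)^{\Theta}\sigma_p(\bh),\qquad
\sigma_p(\bh)=\int_{\mathbb Z_p}\prod_{i=1}^kf_i\bigl(p^{v_p(t+h_i)}\bigr)\,dt .
\]

For $k=2$, fixed shifts and the functions $\tau_m$ of integer order, this was recently proved by Walsh \cite{Wa}; see \cite{HLWW} for shifted primes. For $k\ge3$ the problem is open even when every $f_i$ is $\tau$. Browning \cite{Br} and Blomer \cite{Bl} evaluated the triple sum on average over the shifts, and there are results for almost all shifts in \cite{MRT} for two factors and in \cite{MRSTT} for more. When the shifts range up to a power of $x$, these results allow a power of $x$ exceptions. We reduce this to a power of $\ln x$, and leave two of the shifts completely free.

\begin{stm}{Theorem}
Let $k\ge3$, let $f_1,\dots,f_k$ be as above, and let $\vartheta>\sum_i(\kappa_i-1)^2$. There is $\delta>0$ with the following property. For all large $x$ there are sets $\mathcal E(h_1,\dots,h_{j-1})$, $3\le j\le k$, each with at most $(\ln x)^{\vartheta}$ elements, such that
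\[
S(x;\bh)=M(x;\bh)\bigl(1+O((\ln x)^{-\delta})\bigr)
\]
for all distinct integers $h_1,\dots,h_k\in[0,x]$ with $h_j\notin\mathcal E(h_1,\dots,h_{j-1})$ for $3\le j\le k$. The constants depend only on the $f_i$ and on $\vartheta$.
\end{stm}

\begin{stm}{Corollary}
Let $\vep>0$ and $1\le a\le x$. Then
\[
\sum_{n\le x}\tau(n)\tau(n+a)\tau(n+h)\sim\Sg\,x(\ln x)^3,\qquad
\sum_{n\le x}\frac{\tau(n)}{\tau(n+a)\tau(n+h)}\sim\frac{\Sg\,x}{\pi}
\]
for all $1\le h\le x$ with at most $(\ln x)^{3+\vep}$ and $(\ln x)^{3/2+\vep}$ exceptions respectively. In each case $\Sg$ is the corresponding product $\Sg(0,a,h)$.
\end{stm}

The theorem does not decide whether a given triple, such as $(0,1,2)$, is exceptional. That problem remains open.

The proof shows that, after a simple model is subtracted, \emph{all} translates of a divisor function by amounts up to $x$ are almost orthogonal (Lemma 13). Bessel's inequality, used as in work on slim exceptional sets \cite{Wo}, then allows only a few of them to correlate with the product of the other factors.

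The orthogonality comes from the dilation method of Tao \cite{Ta}, Helfgott and Radziwi{\l\l} \cite{HR} and Pilatte \cite{Pi}. From \cite{O2} we take the ideas of attaching many small and large prime labels to an integer, of comparing with independent labels, and of subtracting correlations with longer shifts. The model of Lemma 7 follows Walsh \cite{Wa}, and Lemma 8 follows \cite{MR,Wa}. Our comparison with independent labels is different from theirs. It rests on an inequality for functions of low degree (Lemma 9) and needs no classification of closed walks. It is indifferent to the size of the shift, and it saves a factor $\exp(c(\ln\ln x)^2)$. We use both features. The only recent result that we quote is the zero-free half-plane of \cite{O1}.

\medskip
The following notation is used throughout.

$x$ is a large integer, $L=\ln x$, and $e(t)=e^{2\pi it}$.

$C$ is a constant depending on the $f_i$, not always the same, and $A$ is an arbitrarily large constant.

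$n_w$ is the largest divisor of $n$ composed of primes $p\le w$.

A \emph{Haar random} $N$ is a uniformly distributed element of $\prod_p\mathbb Z_p$.

With $\kappa_0=\min(1,\kappa_1,\dots,\kappa_k)$, we put
\[
\ell=\lfloor L^{1/100}\rfloor,\quad \Lambda=\ell^{1/1000},\quad
J=\Bigl\lfloor\frac{\kappa_0\ln\Lambda}{100}\Bigr\rfloor,\quad
R=e^{\ell^{3/2}},\quad y=e^{\ell^7},\quad Z=\lceil e^{\ell^8}\rceil .
\]
Thus $\ell^J$ exceeds every power of $L$, while $L^{O(\ell J)}=R^{o(1)}$.

The \emph{ranges} $\cR_1,\dots,\cR_5$ consist of the numbers whose logarithm lies in
\[
(\Lambda,\Lambda^2],\quad(\Lambda^2,\Lambda^3],\quad(\ell^2,\ell^3],\quad(\ell^4,\ell^5],\quad(\ell^5,\ell^6]
\]
respectively. A \emph{block} $\cP$ is the set of primes in an interval $(P,2P]$ contained in a range, with $P$ a power of $2$. We write $\cL(\cP)=\sum_{p\in\cP}1/p$.

A block is \emph{simple} for $n$ if it contains exactly one prime factor of $n$, counted with multiplicity. $\cT$ is the set of $n$ with at least $20J$ simple blocks in each range.

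\head{2. Auxiliary assertions}

\begin{stm}{Lemma 1}
Let $\chi$ be a character modulo $q$, and let $\delta_\chi$ be $1$ if $\chi$ is principal and $0$ otherwise. For $P\ge2$ and real $t$,
\[
\sum_{P<p\le2P}\frac{\chi(p)}{p^{1/2+it}}\ll P^{2/5}\ln^2\bigl(q(|t|+2)\bigr)+\frac{\delta_\chi P^{1/2}}{1+|t|}.
\]
\end{stm}

By \cite[Theorem 1.1]{O1}, no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$. The lemma follows by the explicit formula and partial summation.

\begin{stm}{Lemma 2}
For $T\ge1$ and any finite sequence $a_n$,
\[
\sum_{\chi\bmod q}\int_{-T}^T\Bigl|\sum_na_n\chi(n)n^{-it}\Bigr|^2dt\ll\sum_n(qT+n)|a_n|^2 .
\]
\end{stm}

This is due to Gallagher \cite{Ga}.

\begin{stm}{Lemma 3}
If $|\theta-c/r|\le r^{-2}$ and $(c,r)=1$, the matrix $(e(\theta uv))_{u\le U,\,v\le V}$ has operator norm $\ll(UV/r+U+V+r)^{1/2}\ln 2r$.
\end{stm}

This is Vinogradov's bilinear estimate; see \cite[Chapter 13]{IK}.

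\begin{stm}{Lemma 4}
If $\ln w\ge3A$ and $D\ge1$, the proportion of $n\le2x$ with $n_w>D$ is $\ll_AD^{-A/\ln w}$. The same bound holds for the probability that $N_w>D$.
\end{stm}

This is Rankin's bound: the function $n_w^{A/\ln w}$ has bounded mean.

Every fixed power of $\tau$ has mean at most $L^C$ up to $x^2$. Hence a set of $n\le2x$ of proportion $\eta$ contributes at most $xL^C\eta^{1/2}$ to a sum of products of boundedly many shifted divisor functions. We use this without comment.

\head{3. Basic assertions}

We begin with a form of the Kubilius model.

\begin{stm}{Lemma 5}
Let $m_1,\dots,m_K$ be integers, and let $w=x^{1/u}\ge e^3$ with $u\ge(K\ln L)^3$. Let $n$ be uniform on an interval of at least $x$ integers, and let $N$ be Haar random. The laws of $((n+m_i)_w)_{i\le K}$ and $((N+m_i)_w)_{i\le K}$ differ by $O(Ke^{-u/(8K)})$ in total variation.
\end{stm}

\pf Let $s$ be the least common multiple of the $(N+m_i)_w$. The tuple is determined by $s$ and the class $c$ of $N$ modulo $s$. For given $s$ there are at most $\min(s,\prod_{p\mid s}K)$ possible classes. The pair $(s,c)$ occurs when $N\equiv c\pmod s$ and, for every $p\le w$, $N$ avoids at most $K$ of the $p$ lifts of $c$ modulo $ps$. Apply Bonferroni's inequalities to order $m=\lceil u/8\rceil$. The two probabilities of $(s,c)$ differ by
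\[
\ll\frac1s\,\frac{(2K\ln L)^m}{m!}+\frac{w^{2m}}x\le\frac{e^{-2m}}s+x^{-1/2}.
\]
The sum of this over the pairs with $s\le x^{1/8}$ is $\ll L^{4K}e^{-2m}+x^{-1/4}\ll e^{-u/8}$. By Lemma 4, the event $s>x^{1/8}$ has Haar probability $O(Ke^{-u/(8K)})$. The same bound for $n$ follows by subtraction.

\medskip
By Cauchy's inequality, Lemma 5 also compares the means of products of boundedly many divisor functions of the $(n+m_i)_w$. The error is $O(L^{-A})$ if $u\ge(\ln L)^4$.

\begin{stm}{Lemma 6}
Let $g_i$ be at most $k$ multiplicative functions with $0\le g_i\le\tau^C$, let $h_i\in[0,x]$ be distinct, and put $\Pi=\exp\sum_i\sum_{p\le x}(g_i(p)-1)/p$. Then
\[
\sum_{n\le x}\prod_ig_i(n+h_i)\ll_\vep x\Pi L^\vep .
\]
If $g_j(p)\ge\kappa_0$ for $p\le y$, the terms with $n+h_j\notin\cT$ contribute $\ll x\Pi\Lambda^{-\kappa_0/10}$.
\end{stm}

\pf Take $u=(\ln L)^4$ and $w=x^{1/u}$. Every fixed power of $\tau(n/n_w)$ has mean $u^{O(1)}$ over $n\le2x$. By H\"older's inequality and Lemma 5, it is enough to estimate the expectation of
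\[
G=\prod_ig_i((N+h_i)_w)^{1+\eta}
\]
for a small fixed $\eta>0$. Let $\mathcal D=\prod_{i<j}|h_i-h_j|$. The factor of $\E G$ at $p$ is
\[
1+\frac1p\sum_i\bigl(g_i(p)^{1+\eta}-1\bigr)+O(p^{-2})
\]
if $p\nmid\mathcal D$, and is $1+O(1/p)$ otherwise. Since $\sum_{p\mid\mathcal D}1/p\ll\ln\ln L$, we get $\E G\ll\Pi L^{O(\eta)}$. This gives the first claim.

If $N+h_j\notin\cT$, then $2^{20J-\nu}\ge1$, where $\nu$ is the number of simple blocks in some range. The factors of $G2^{-\nu}$ at different blocks are independent. The factor of $\E G$ at a block $\cP$ is $1+o(1)$, and the event that $\cP$ is simple for $N+h_j$ contributes at least $(\kappa_0^{1+\eta}-o(1))\cL(\cP)$ to it. So the weight $2^{-\nu}$ multiplies this factor by at most $1-\kappa_0\cL(\cP)/3$. In each range $\sum\cL(\cP)\ge\ln\Lambda-1$. The total gain is therefore $2^{20J}\Lambda^{-\kappa_0/3}\le\Lambda^{-\kappa_0/6}$, which suffices when $\eta$ is small.

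\begin{stm}{Lemma 7}
Let $f$ be a divisor function of order $\kappa$. Put $V_y=\prod_{p\le y}(1-1/p)$ and $\lambda_f=(V_yL)^{\kappa-1}/\Gamma(\kappa)$. There is a real function $\lambda$ on $[1,x^2]$, bounded by $L^C$, such that
\[
\lambda(m)=\lambda_f\bigl(1+O(L^{-1/2})\bigr)\qquad(xe^{-\sqrt L}\le m\le2x),
\]
and such that $\rho(m)=(f(m)-\lambda(m))\one_{m_y=1}$ satisfies
\begin{equation}\label{rho}
\sum_{m\le w}\rho(m)\ll we^{-\ell^3}+x^{1/4}\qquad(w\le x^2).
\end{equation}
\end{stm}

\pf We use the Selberg--Delange method \cite[Chapter II.5]{Te}. We have
\[
F(s)=\sum_{m_y=1}\frac{f(m)}{m^s}=\zeta(s)^\kappa G(s),\qquad G(s)=(1+O(1/y))\prod_{p\le y}(1-p^{-s})^\kappa,
\]
where $G$ is regular and $O(L^C)$ for $\operatorname{Re}s\ge1-2/\ln y$. Apply Perron's formula with height $T=e^{\ell^4}$. The classical zero-free region lets us move the contour to $\operatorname{Re}s=1-1/\ln y$. For $x^{1/5}\le w\le x^2$ this gives
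\[
\sum_{m\le w,\ m_y=1}f(m)=\frac1{2\pi i}\int_{\mathcal C}F(s)w^s\frac{ds}s+O(wL^CT^{-1/4}).
\]
Here the loop $\mathcal C$ starts and ends at $1-1/\ln y$ and goes round $1$ at distance $1/L$. Define $V_y\lambda(w)$ as the derivative of the main term with respect to $w$. Then $|\lambda(w)|+w|\lambda'(w)|\le L^C$ on $[1,x^2]$.

On $\mathcal C$ we have $F(s)=V_y^\kappa(s-1)^{-\kappa}(1+O(|s-1|\ln y))$, so Hankel's formula gives the stated value of $\lambda$. For the function $f=1$ the main term above is $V_yw$. Using this case to sum $\lambda(m)\one_{m_y=1}$ by parts, we obtain \eqref{rho}.

\medskip
A \emph{twist} is a function $\xi(n)=\chi_1(n)n^{it_1}$, where $\chi_1$ has modulus at most $\ell^J$ and $|t_1|\le x^5$. It has absolute value $1$ at every prime exceeding $e^\Lambda$.

\begin{stm}{Lemma 8}
Let $\xi$ be a twist, let $q\ge1$, and let $\cP\subset(P,2P]$ be a block in $\cR_3$. Put
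\begin{equation}\label{G}
G(n)=\sum_{\substack{pms=n,\ (pm,q)=1\\ p\in\cP,\ m\le M_1,\ s\le M_2}}\xi(pm)\rho(m)\alpha(s),
\end{equation}
where $|\alpha(s)|\le R\tau(s)^C$, $M_1\ge x^{3/4}$, $M_2\ge1$ and $2PM_1M_2\le Y\le x^2$. If $H$ is an integer with $e^{\ell^4}\le H\le Y/q$, then
\[
\sum_{n\in\mathbb Z}\Bigl|\sum_{j=1}^HG(n+qj)\Bigr|^2\ll H^2Ye^{-\ell^2/10}.
\]
\end{stm}

\pf Put $T=Y/(qP)\ge1$. For a class $c$ modulo $q$ define
\[
g_c(w)=\frac Tw\sum_{\substack{w<n\le we^{1/T}\\ n\equiv c\ (q)}}G(n)\quad(w>0),\qquad g_c(w)=0\quad(w\le0).
\]
For $n\equiv c$, the inner sum in the lemma differs from $\int_n^{n+qH}g_c$ by at most the sum of $|G(n+qj)|$ over $0<j\le P$ and $H<j\le H+P$. The squares of these errors add up to $O(P^2YR^3)$, which is acceptable. By Cauchy's inequality it remains to prove that $\sum_c\int|g_c|^2\ll(Y/q)e^{-\ell^2/10}$.

Sort the classes by $g=(c,q)$, and note that $(n,q)=(s,q)$ in \eqref{G}. Plancherel's theorem for the Mellin transform and the orthogonality of characters give
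\[
\sum_c\int|g_c|^2\ll\sum_{g\mid q}\frac1{\varphi(q/g)}\sum_{\chi\bmod q/g}\int|D_1D_2D_3|^2\min\Bigl(1,\frac{T^2}{t^2}\Bigr)dt,
\]
where, with the variables restricted as in \eqref{G},
\[
D_1=\sum_p\frac{\xi(p)\chi(p)}{p^{1/2+it}},\quad
D_2=\sum_m\frac{\rho(m)\xi(m)\chi(m)}{m^{1/2+it}},\quad
D_3=\sum_{(s,q)=g}\frac{\alpha(s)\chi(s/g)}{s^{1/2+it}}.
\]
Unless $\chi\chi_1$ is principal and $|t-t_1|\le e^{\ell^2}$, Lemma 1 gives
\[
|D_1|^2\ll Pe^{-\ell^2/6}\ln^4(|t|+x).
\]
Apply Lemma 2 to $D_2D_3$ on $|t|\le2^iT$, $i\ge0$. Each $n=ms\le Y/P$ belongs to one value of $g$, so the weighted sum over $g$ and $\chi$ of these mean squares is $\ll R^3(2^iT+Y/(qP))\ll R^32^iT$. This part of the integral is thus $\ll R^4(Y/q)e^{-\ell^2/6}$.

The remaining part involves at most one $\chi$ for each $g$. The condition $(m,q)=1$ changes the sum in \eqref{rho} by $O(wL^C/y)$, so partial summation gives $|D_2|^2\ll M_1e^{-\ell^3}$. Also $|D_1|^2\ll P$ and
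\[
|D_3|^2\le\frac{M_2}g\sum_{(s,q)=g}\frac{|\alpha(s)|^2}s .
\]
This part is therefore $\ll R^3(Y/q)e^{\ell^2-\ell^3}$, and the lemma follows.

\medskip
Let $\omega=(\omega_q)$ be a finite family of independent uniform residues modulo distinct primes $q$. A function of $\omega$ has \emph{degree at most} $t$ if it is a sum of functions, each depending on at most $t$ coordinates. For a tuple $\bq$ of these primes and an integer $z$, let $\Phi^{\bq\to z}$ be the function obtained from $\Phi$ by setting $\omega_q=z$ for all $q$ in $\bq$.

\begin{stm}{Lemma 9}
Let $\bq=(q_1,\dots,q_m)$ have independent random entries, with $\mathbb P(q_i=q)\le\ell^7/q$. Let $\Omega$ be a set of tuples with distinct entries. Let $z$ be a random integer which, conditionally on any $\bq\in\Omega$, lies in each class modulo each $q_i$ with probability at most $1/\Delta$. Suppose that $(\bq,z)$ is independent of $\omega$. If $\Phi$ has degree at most $\ell^{10}$, then
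\[
\E\,\one_\Omega(\bq)\,|\Phi^{\bq\to z}-\Phi|^2\le\frac{\ell^{18m}}\Delta\,\E|\Phi|^2 .
\]
\end{stm}

\pf Let $\E_q$ denote averaging over $\omega_q$. For $\bq\in\Omega$ and $I\subset\{1,\dots,m\}$ put
\[
\partial_I=\prod_{i\in I}(1-\E_{q_i}),\qquad\Phi_I=\partial_I\prod_{i\notin I}\E_{q_i}\Phi,\qquad q_I=\prod_{i\in I}q_i .
\]
Then $\Phi^{\bq\to z}-\Phi=\sum_{I\ne\emptyset}(\Phi_I^{\bq\to z}-\Phi_I)$. For nonempty $I$, the law of $z$ modulo $q_I$ has density at most $q_I/\Delta$ with respect to the uniform law; in particular $q_I/\Delta\ge1$. Hence, for fixed $\bq$,
\[
\E|\Phi_I^{\bq\to z}-\Phi_I|^2\le\frac{4q_I}\Delta\,\E|\partial_I\Phi|^2 .
\]
In the orthogonal Efron--Stein decomposition of $\Phi$ (see \cite[Chapter 8]{OD}), every component involves at most $\ell^{10}$ coordinates. The operator $\partial_I$ keeps the components which involve all $q_i$ with $i\in I$. Therefore the sum of $\E|\partial_I\Phi|^2$ over all distinct $(q_i)_{i\in I}$ is at most $\ell^{10|I|}\E|\Phi|^2$. Averaging over $\bq$ and applying Cauchy's inequality to the sum over $I$, we get the lemma with the constant $4\cdot2^m(1+\ell^{17})^m\le\ell^{18m}$.

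\medskip
Next we replace the shift $uv$ by a long average of shifts. Let $e^{\ell^4}\le U,V\le x$ and $H=\lceil UV/R^2\rceil$. Let $\tilde u$ be $u$ rounded down to a multiple of $\lceil U/R^6\rceil$, and define $\tilde v$ likewise with $V$. Put
\[
K(u,v,j)=\frac1H\,\one_{0<j-\tilde u\tilde v\le H}\sum_{c/r}e\Bigl(\frac{c(uv-j)}r\Bigr),
\]
where $c/r$ runs over the reduced fractions in $[0,1)$ with $r\le R$. This kernel is real, and $|K|\le R^2/H$.

\begin{stm}{Lemma 10}
For every real $\theta$, the matrix
\[
\Bigl(e(\theta uv)-\sum_jK(u,v,j)e(\theta j)\Bigr)_{u\le U,\ v\le V}
\]
has operator norm $\ll(UV)^{1/2}R^{-1/3}$.
\end{stm}

\pf Let $\eta\equiv\theta-c/r\pmod1$ with $|\eta|\le1/2$, and let $D(\eta)=H^{-1}\sum_{j=1}^He(\eta j)$. The fraction $c/r$ contributes $e(cuv/r+\eta\tilde u\tilde v)D(\eta)$ to the sum over $j$. Since $|\eta D(\eta)|\le1/H$, replacing $\tilde u\tilde v$ by $uv$ changes this by $O(R^{-4})$. So the entries of the matrix are
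\[
e(\theta uv)\Bigl(1-\sum_{c/r}D(\eta)\Bigr)+O(R^{-2}).
\]
All the fractions except the nearest to $\theta$ contribute $O(R^4/H)$ to the bracket, which is therefore bounded. Choose a reduced fraction with $r\le UV/R$ and $|\theta-c/r|\le R/(rUV)$. If $r\le R$, the bracket is $O(1/R)$. If $r>R$, apply Lemma 3.

\medskip
We now define the graph. Fix $h$ with $0<|h|\le x$. Choose $20J$ blocks in each of $\cR_1,\cR_2$, called \emph{small}, and $J$ blocks in each of $\cR_4,\cR_5$, called \emph{large}. The blocks in $\cR_1,\cR_4$ are \emph{left}, and those in $\cR_2,\cR_5$ are \emph{right}. Delete from them the primes dividing $h$. Each chosen block still has $\ell^{-7}\le\cL(\cP)\le1$. Let $\cL_1$ and $\cL_2$ be the products of $\cL(\cP)$ over the large left and the large right blocks, and let $\cL=\cL_1\cL_2$. Let $\mathcal A$ be the set of products of one prime from each left block, and define $\mathcal B$ likewise with the right blocks.

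Give each block $\ell$ \emph{slots}. A \emph{list} $\bd$ assigns to every slot a prime of its block, and $d$ denotes the product of these primes. A \emph{left vertex} is a triple $(z,\bd,a)$ with $z\in\mathbb Z$ and $a\in\mathcal A$. Its \emph{labels} are the entries of $\bd$ and the prime factors of $a$. A function on left vertices is \emph{symmetric} if it is invariant under the permutations of the $\ell+1$ labels of each left block. A left vertex is \emph{active} for $N$ if its labels are distinct, they all divide $N+hz$, and no other prime of a small left block divides $N+hz$. The same notions for right vertices $(z,\bd,b)$, $b\in\mathcal B$, are defined using the right blocks.

For functions $\Phi$ on left vertices and $\Psi$ on right vertices, put
\[
Q_0(\Phi,\Psi)=\sum_{z,\bd,a,b}\Phi(z,\bd,a)\Psi(z+d,\bd,b).
\]
Let $I$ be a nonempty set of slots of large left blocks, and $I'$ a nonempty set of slots of large right blocks. Let $\cP_s$ be the block of a slot $s$, and put
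\[
Q_{I,I'}(\Phi,\Psi)=\prod_{s\in I\cup I'}\cL(\cP_s)^{-1}\sum_{z,j,\bd,\bd',a,b}K(u,v,j)\,\Phi(z,\bd,a)\Psi(z+d_0j,\bd',b).
\]
Here $\bd$ and $\bd'$ agree outside $I\cup I'$, the product of their entries there is $d_0$, and we require $(da,d'b)=d_0$. The number $u$ is the product of the entries of $\bd'$ in $I$, and $v$ is the product of the entries of $\bd$ in $I'$. The kernel is formed with $U,V$ equal to the largest possible values of $u,v$. Finally, put
\[
Q=Q_0-\sum_{I,I'}(-1)^{|I|+|I'|}Q_{I,I'}.
\]
There are $R^{o(1)}$ pairs $(I,I')$. The number of choices of labels, the steps $d$ and $d_0j$, and the absolute row and column sums of these forms are all at most $Z^{o(1)}$.

\begin{stm}{Lemma 11}
In any interval of at least $x$ integers, all but a proportion $O(Z^{-4})$ of the $N$ have the following property. If $\Phi$ and $\Psi$ are symmetric and are supported on active vertices with $1\le z\le Z$, then
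\[
|Q(\Phi,\Psi)|\le100\,\ell^{-J/2}\cL^{1/2}\|\Phi\|_2\|\Psi\|_2 .
\]
\end{stm}

\pf First let $N$ be Haar random, and fix its residues modulo the primes of the small blocks. For $q$ in a large block put $\omega_q\equiv-N/h\pmod q$. Then $q\mid N+hz$ means $\omega_q=z$.

Consider a function $\Phi$ as in the lemma which depends on $\omega$. Its value at a vertex $\bw$, when $\bw$ is active, is a function $\Phi(\bw;\omega)$ of those $\omega_q$ for which $q$ is not a label of $\bw$. We regard this function as defined for all $\omega$, and take it to be zero if $\bw$ can never be active. It is symmetric in $\bw$. We say that $\Phi$ has degree at most $t$ if every $\Phi(\bw;\cdot)$ does. The main step is to show that
\begin{equation}\label{low}
|\E Q(\Phi,\Psi)|\le3\ell^{-J/2}\cL^{1/2}\bigl(\E\|\Phi\|_2^2\;\E\|\Psi\|_2^2\bigr)^{1/2}
\end{equation}
whenever $\Phi$ and $\Psi$ have degree at most $\ell^{10}$.

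\smallskip
$1^\circ$. Normalization. Make the large labels independent random variables, a label of $\cP$ taking the value $q$ with probability $1/(q\cL(\cP))$. Put
\[
|\Phi|^2=\sum\E|\Phi(\bw;\omega)|^2,
\]
where the sum is over $z$ and the small labels, and the mean is over $\omega$ and the large labels. Then $\E\|\Phi\|_2^2=\cL^\ell\cL_1|\Phi|^2$ and $\E\|\Psi\|_2^2=\cL^\ell\cL_2|\Psi|^2$. So \eqref{low} says that $\cL^{-\ell-1}|\E Q|\le3\ell^{-J/2}$ when $|\Phi|=|\Psi|=1$, which we now assume.

Take a term of $Q_0$ or $Q_{I,I'}$, joining vertices $\bw,\bw'$ at positions $z,z'$. Let $\bq$ be the tuple of large labels of $\bw$ outside the common slots, and define $\bq'$ likewise for $\bw'$. Let $\Omega$ be the event that the large primes in the common slots, in $\bq$ and in $\bq'$ are all distinct. The labels in the common slots divide $z'-z$. Conditioning on both vertices being active, we get
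\begin{equation}\label{palm}
\cL^{-\ell-1}\E Q_0=\sum\E\bigl[\one_\Omega\,\Phi(\bw;\cdot)^{\bq'\to z'}\,\Psi(\bw';\cdot)^{\bq\to z}\bigr].
\end{equation}
The same formula holds for $Q_{I,I'}$, with an extra factor $HK(u,v,j)$ and with $j$ uniform on its interval.

Given the position and the small entries of the list, at most one value of the small part of $a$ can give an active vertex. The same is true of $b$. Hence Cauchy's inequality bounds sums of the shape \eqref{palm} by the product of the two corresponding norms, with no loss.

\smallskip
$2^\circ$. Removal of the conditioning. We delete the two substitutions from \eqref{palm} by Lemma 9.

In $Q_0$ we have $m=J$. To estimate $\sum\E\one_\Omega|\Phi^{\bq'\to z'}-\Phi|^2$, we may permute the labels of the small left blocks at random, since $\Phi$ is symmetric. The product $da$ is unchanged, while the small part of $a$ becomes uniform on $(\ell+1)^{20J}$ distinct integers below $e^{\ell^4}$. The resulting positions $z'=z+d$ are distinct modulo every large prime not dividing $da$. So we may take $\Delta=\ell^{20J}$, and the sum is at most $\ell^{-2J}$. The small right blocks do the same for $\Psi$. Deleting the substitutions thus changes \eqref{palm} by $O(\ell^{-J})$.

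In $Q_{I,I'}$ we have $m\le3\ell J$, and the randomness of $j$ gives $\Delta=e^{\ell^4}/2$. The change is $O(R^2\ell^{27\ell J}e^{-\ell^4/2})$.

We may now delete $\one_\Omega$ too. Indeed, $\Phi$ and $\Psi$ vanish at vertices with a repeated label, and, given $\bw$, the probability that $\bq'$ contains one of its labels is at most $e^{-\ell^4/2}$. This costs $O(R^2e^{-\ell^4/4})$ for each form. The total error in this step is $O(\ell^{-J})$.

\smallskip
$3^\circ$. Independent labels. Let $\Phi_0(z,\bd)$ be $\Phi(\bw;\omega)$ summed over the small part of $a$ and averaged over its large part. Define $\Psi_0$ likewise. Both have norm at most $1$. Put
\[
\langle F,G\rangle=\sum\E\,F(z,\bd)G(z+d,\bd),
\]
and let $\E_I$ denote averaging over the entries in the slots of $I$. After step $2^\circ$, the form $Q_0$ has become $\langle\Phi_0,\Psi_0\rangle$. We have
\[
\Phi_0=\Phi_1+\sum_I(-1)^{|I|-1}\E_I\Phi_0,\qquad\Phi_1=\prod_s(1-\E_{\{s\}})\Phi_0,
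\]
where $s$ runs over the slots of the large left blocks. In each such block, $\Phi_1$ arises from $\Phi$ by averaging over one label and subtracting the average over each of the other $\ell$. The $(\ell+1)^J$ choices of the averaged labels give mutually orthogonal projections of $\Phi$, which have equal norms by symmetry. Hence $|\Phi_1|\le\ell^{-J/2}$. Treating $\Psi_0$ in the same way, we obtain
\[
\Bigl|\langle\Phi_0,\Psi_0\rangle-\sum_{I,I'}(-1)^{|I|+|I'|}\langle\E_I\Phi_0,\E_{I'}\Psi_0\rangle\Bigr|\le2\ell^{-J/2}.
\]

Fix $I$, $I'$, $\omega$ and the entries outside $I\cup I'$. Then $\E_I\Phi_0$ depends only on $z$ and the entries in $I'$. Let $F(z,v)$ be its conditional mean given their product $v$. Define $G(z,u)$ from $\E_{I'}\Psi_0$ in the same way. The difference between $\langle\E_I\Phi_0,\E_{I'}\Psi_0\rangle$ and what $Q_{I,I'}$ has become is made up of the expressions
\[
\E_{u,v}\sum_zF(z,v)\Bigl(G(z+d_0uv,u)-\sum_jK(u,v,j)G(z+d_0j,u)\Bigr).
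\]
Each value of $u$ has probability at most $R^{o(1)}/U$, and each value of $v$ at most $R^{o(1)}/V$. Take Fourier transforms in $z$, apply Lemma 10 at each frequency, and use Cauchy's inequality in the fixed variables. The difference is $O(R^{-1/3+o(1)})$. Summing over $I,I'$ proves \eqref{low}.

\smallskip
$4^\circ$. Passage to integers. Let $\mathcal M(N)$ be the matrix of $Q$, compressed to the symmetric functions on active vertices with $1\le z\le Z$. Applying $\mathcal M$ or $\mathcal M^*$ raises the degree by at most $3\ell J$, since it introduces only the conditions $\omega_q=z$ for the large labels outside the common slots. Put $n=\ell^8$, so that $3\ell Jn\le\ell^{10}$. Start from the projection of a basis vector, which has degree $0$, and apply $\mathcal M^*,\mathcal M,\dots$ alternately, $n$ times in all. At each step use \eqref{low}, pairing the function with its image. There are fewer than $Z^2$ basis vectors, so
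\[
\E\operatorname{tr}(\mathcal M\mathcal M^*)^n\le Z^2\bigl(3\ell^{-J/2}\cL^{1/2}\bigr)^{2n}.
\]
This remains true after averaging over the small residues.

The trace is a linear combination of indicators that $2n$ given vertices are active, and the absolute values of the coefficients add up to $Z^{O(n)}$. By Lemma 5 with $K=2n$ and $w=y$, its mean over our interval differs from its Haar mean by $O(Z^{O(n)}e^{-\ell^{84}})$, which is negligible. As $\|\mathcal M\|^{2n}\le\operatorname{tr}(\mathcal M\mathcal M^*)^n$ and $100>3e^3$, Markov's inequality completes the proof.

\begin{stm}{Lemma 12}
Put $X=xL$. Let $\beta$ have the form \eqref{G}, with $q=|h|$, $|\alpha|\le L^C\tau^C$, $M_1\ge x^{3/4}$ and $2PM_1M_2\le X/\max\mathcal A$. Let $\gamma$ be supported on $[1,X/\max\mathcal B]$, with $|\gamma|\le L^C\tau^C$. Suppose that $\alpha$ vanishes on multiples of the primes in small left blocks, and $\gamma$ on multiples of those in small right blocks. Then
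\[
\Sigma=\sum_{\substack{a\in\mathcal A,\ b\in\mathcal B\\ bm'-am=h}}\xi(a)\beta(m)\gamma(m')\ll xL^C\ell^{-J/2}\cL .
\]
\end{stm}

\pf Let $d_1$ be the product of the entries of $\bd$ in left blocks, and put
\[
\Phi^*(n,\bd,a)=\xi(d_1a)\,\beta\Bigl(\frac n{da}\Bigr),\qquad
\Psi^*(n,\bd,b)=\overline{\xi(d_1)}\,\gamma\Bigl(\frac n{db}\Bigr).
\]
These are taken to be zero if a label is repeated or the quotient is not a positive integer. Put $\Phi_N(z,\bd,a)=\Phi^*(N+hz,\bd,a)\one_{1\le z\le Z}$, and define $\Psi_N$ likewise. These functions are symmetric, are supported on active vertices, and vanish for $|N|>2XZ$.

Let $D$ be the number of lists. Since $|\mathcal A|/\max\mathcal A\le\cL_1$, the moments of $\tau$ give
\[
\sum_N\|\Phi_N\|_2^2\ll ZDxL^C\cL_1,\qquad\sum_N\|\Phi_N\|_2^4\ll xZ^{2+o(1)},
\]
and similarly for $\Psi_N$. There are $O(XZ^{-3})$ values of $N$ excluded by Lemma 11. By H\"older's inequality they contribute $O(xZ^{-1/2+o(1)})$ to $\sum_NQ(\Phi_N,\Psi_N)$.

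Let $Q^*$, $Q_0^*$, $Q_{I,I'}^*$ be the values of our forms at $\Phi^*,\Psi^*$ when every step is multiplied by $h$. A term of $Q^*$ with step $ht$ is counted $Z-t$ times in $\sum_NQ(\Phi_N,\Psi_N)$, and $t\le Z^{o(1)}$. Hence
\begin{equation}\label{Qstar}
Q^*=\frac1Z\sum_NQ(\Phi_N,\Psi_N)+O(xZ^{-1/2})\ll DxL^C\ell^{-J/2}\cL .
\end{equation}

We have $Q_0^*=D'\Sigma$, where $D'=\prod_{\cP}(|\cP|-1)\cdots(|\cP|-\ell)\ge D/2$. It remains to bound $Q^*_{I,I'}$. Let $u'$ be the product of the entries of $\bd$ in $I$, and $v'$ the product of those of $\bd'$ in $I'$. After cancelling $d_0$, we are summing
\[
K(u,v,j)\,\xi(u'a)\overline{\xi(u)}\,\beta(m)\gamma(m')\quad\text{over}\quad uv'bm'-u'vam=hj .
\]
The number of ways to fill the common slots depends only on $I,I'$, and is at most $DR^{o(1)}/(UV)$.

To separate the condition $(u'va,uv'b)=1$, colour the primes red or blue at random, and require the primes of $u'va$ to be red and those of $uv'b$ to be blue. The probability of this is $0$ if the condition fails, and otherwise is a fixed number of size $R^{-o(1)}$. Now fix the colouring, the fraction $c/r$ in $K$, the classes of $u,v$ modulo $r$, and the values $\tilde u,\tilde v$. Apart from the colouring there are at most $R^{17}$ choices. Up to a unimodular factor, we are left with
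\[
\frac1H\sum_{0<j-\tilde u\tilde v\le H}e\Bigl(-\frac{cj}r\Bigr)\sum_nG(n-hj)G'(n).
\]
Here $G$ collects the variables $u',v,a,m$, and $G'$ collects $u,v',b,m'$. Both are supported on $[1,Y]$ with $Y=UVX$.

An integer up to $x^2$ is divisible by only $R^{o(1)}$ tuples of labels. Hence $\|G'\|_2\ll RY^{1/2}$, and $G$ satisfies the hypotheses of Lemma 8 once $u'va$ is absorbed into $s$. We may take $q=|h|r$ there, since the primes dividing $pm$ in \eqref{G} exceed $r$. Split $j$ into classes modulo $r$; each class has between $e^{\ell^4}$ and $Y/q$ terms. By Cauchy's inequality and Lemma 8, the last display is $O(YRe^{-\ell^2/20})$. Therefore
\[
\sum_{I,I'}|Q^*_{I,I'}|\ll DXR^{19}e^{-\ell^2/20}.
\]
This is smaller than the bound in \eqref{Qstar}, and the lemma follows.

\medskip
We can now prove the orthogonality of translates. Let $y_0=L^{A_0}$, with $A_0$ a fixed constant. A \emph{weight} is a function
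\[
W(n)=c\prod_{i\le t}g_i\bigl((n+m_i)_{y_0}\bigr),
\]
where $t\le2k$, $0\le c\le L^C$, each $g_i$ is one of $f_1,\dots,f_k$, and the integers $m_i\in[0,x]$ need not be distinct.

\begin{stm}{Lemma 13}
Let $f,g$ be among $f_1,\dots,f_k$. Let $\rho$ be attached to $f$ by Lemma 7, and let $\rho^*$ be any function with $|\rho^*|\le L^C\tau^C$. Put
\[
\psi(n)=\one_\cT(n)f(n_y)\rho(n/n_y),\qquad\psi^*(n)=\one_\cT(n)g(n_y)\rho^*(n/n_y).
\]
Then for every weight $W$, all distinct $h',h''\in[0,x]$ and every $A$,
\[
\sum_{n\le x}W(n)\psi(n+h')\psi^*(n+h'')\ll_{A,A_0}xL^{-A}.
\]
\end{stm}

\pf Write $g_i(n_{y_0})=\sum_{d\mid n_{y_0}}(g_i*\mu)(d)$, and discard the terms with $d>D_0=\ell^{J/(40k)}$. This matters only when $n_{y_0}>D_0$. Since $\ln D_0/\ln y_0\gg\ln L$, Lemma 4 shows that the error is acceptable. What remains of $W$ is a combination of at most $\ell^{J/20}$ residue classes, with moduli $r\le\ell^{J/20}$ and coefficients $O(L^C\ell^{J/20})$. Put $h=h''-h'$. It is enough to prove that
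\begin{equation}\label{ap}
\sum_{\substack{h'<n\le h'+x\\ n\equiv c\ (r)}}\psi(n)\psi^*(n+h)\ll rx\ell^{-J/3}.
\end{equation}

For $n$, mark the first $20J$ simple blocks in $\cR_1$, the first simple block in $\cR_3$, and the first $J$ in $\cR_4$. For $n+h$, mark the first $20J$ simple blocks in $\cR_2$ and the first $J$ in $\cR_5$. Write
\[
n=apsm,\qquad n+h=bm'.
\]
Here $m=n/n_y$, the prime $p$ comes from the marked block in $\cR_3$, and $a,b$ are the products of the primes from the other marked blocks. Discard the $n$ with $s>x^{1/10}$ or $(abpm,h)>1$. They have proportion $O(Le^{-\Lambda})$, which is negligible.

Fix the marked blocks, and a dyadic range $M_2/2<s\le M_2$. The condition that $n$ lies in $\cT$ and has these marked blocks is now a condition on $s$ alone. It includes that $s$ has no prime factor in these blocks, and it gives $\psi(n)=\kappa^{21J+1}f(s)\rho(m)$, where $\kappa$ is the order of $f$. In the same way $\psi^*(bm')$, restricted to the given marked blocks, is a function $\gamma(m')$ of $m'$ alone. Since $2^{21J}\le L/8$, the inequalities
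\[
m\le M_1=\frac X{2PM_2\max\mathcal A},\qquad m'\le\frac X{\max\mathcal B}
\]
hold for every term, and we impose them. We have $M_1\ge x^{3/4}$.

As $(apm,r)=1$, the indicator of $n\equiv c\pmod r$ equals $\sum_{\chi_1\bmod r}c_{\chi_1}(s)\chi_1(apm)$ with $|c_{\chi_1}|\le1$. By Fourier inversion in $\ln n$, the indicator of $h'<n\le h'+x$ equals $\int_{|t_1|\le x^5}n^{it_1}w(t_1)\,dt_1+O(x^{-3})$ with $\int|w|\ll L$. For each $\chi_1$ and $t_1$ we obtain a sum covered by Lemma 12.

The small blocks can be chosen in at most $(2\Lambda^3)^{40J}\le\ell^{J/8}$ ways, and $P,M_2$ in at most $L^2$ ways. The sum of $\cL$ over all choices of large blocks is at most $\exp(\sum_{p\le y}1/p)\le L$. The sum in \eqref{ap} is therefore $O(rxL^C\ell^{-3J/8})$, as required.

\head{4. Main theorem}

Put $m_i(p)=(1-1/p)\sum_{\nu\ge0}f_i(p^\nu)p^{-\nu}$. We use two models for $f_i$:
\[
f_i^\sharp(n)=\lambda_{f_i}f_i(n_y),\qquad
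f_i^\flat(n)=\lambda_{f_i}f_i(n_{y_0})\prod_{y_0<p\le y}m_i(p).
\]
For $n\le2x$, each of $f_i,f_i^\sharp,f_i^\flat$ is $f_i(n_w)$ times a constant of order $(L/\ln w)^{\kappa_i-1}$, where $w=2x$, $y$, $y_0$ respectively. Let $F_i$ be any one of these three functions. For distinct shifts and any set of indices $i$, Lemma 6 gives
\begin{equation}\label{mom}
\sum_{n\le x}\prod_iF_i(n+h_i)^t\ll xL^{\sum_i(\kappa_i^t-1)+\vep}\qquad(t=1,2).
\end{equation}

Let $\psi_i$ be the function $\psi$ of Lemma 13 for $f=f_i$. By Lemma 4, only $O(xe^{-\ell})$ integers $n\le2x$ have $n/n_y<xe^{-\sqrt L}$, and we may ignore them. For the others, Lemma 7 gives
\begin{equation}\label{dec}
f_i-f_i^\sharp=\psi_i+O\bigl((1-\one_\cT)(f_i+f_i^\sharp)+L^{-1/2}f_i^\sharp\bigr),\qquad\psi_i\ll f_i+f_i^\sharp .
\end{equation}
Call a quantity \emph{small} if it is $O(xL^{\Theta-2\delta})$. By Lemma 6, if $\delta$ is small enough, the error term in \eqref{dec} gives a small sum when multiplied by the other $k-1$ factors $F_j(n+h_j)$.

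\smallskip
$1^\circ$. Orthogonality. Let $g$ be either $\psi_j$ or $f_j^\sharp-f_j^\flat$. We claim that for every weight $W$ and all distinct $h,h'\in[0,x]$,
\begin{equation}\label{orth}
\sum_{n\le x}W(n)g(n+h)g(n+h')\ll xL^{C-A_0},
\end{equation}
where $C$ does not depend on $A_0$. For $\psi_j$ this follows from Lemma 13.

In the other case $g=f_j^\flat\cdot(Y-1)$, where $Y(n)=\prod_{y_0<p\le y}f_j(p^{v_p(n)})/m_j(p)$. By Lemma 5 we may replace $n$ by a Haar random $N$. Then $Y$ has mean $1$ and is independent of all factors that involve only primes up to $y_0$. The factor of $\E\,Y(N+h)Y(N+h')$ at $p$ is $1+O(p^{-2})$, except at the $O(L)$ primes dividing $h-h'$, where it is $1+O(1/p)$. So this mean is $1+O(L/y_0)$, and \eqref{orth} follows.

\smallskip
$2^\circ$. The exceptional sets. Fix $j\ge3$ and distinct $h_1,\dots,h_{j-1}$, and put $F(n)=\prod_{i<j}f_i(n+h_i)$. For either choice of $g$, let $\mathcal H$ be the set of $h$ with the following property: there is a tuple of distinct integers $(h_1,\dots,h_{j-1},h,h_{j+1},\dots,h_k)$ in $[0,x]$ for which
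\[
\Bigl|\sum_{n\le x}F(n)U_h(n)\Bigr|>xL^{\Theta-2\delta},\qquad
U_h(n)=g(n+h)\prod_{i>j}f_i^\flat(n+h_i).
\]
Let $\mathcal E(h_1,\dots,h_{j-1})$ be the union of the two sets $\mathcal H$.

For each $h\in\mathcal H$ choose one such tuple, and let $c_h$ be the sign of the sum. Then
\[
|\mathcal H|\,xL^{\Theta-2\delta}\le\|F\|_2\,\Bigl\|\sum_{h\in\mathcal H}c_hU_h\Bigr\|_2 ,
\]
the norms being taken over $n\le x$. Square this inequality. Estimate $\|F\|_2$ and the diagonal terms by \eqref{mom} and \eqref{dec}, and the other terms by \eqref{orth}. If $A_0$ is large enough, the result is
\[
|\mathcal H|^2L^{2\Theta-4\delta}\ll|\mathcal H|\,L^{\sum_i(\kappa_i^2-1)+2\vep}+|\mathcal H|^2L^{2\Theta-1}.
\]
Hence $|\mathcal H|\ll L^{\sum_i(\kappa_i-1)^2+4\delta+2\vep}$. For small $\delta$ and $\vep$ this gives $|\mathcal E(h_1,\dots,h_{j-1})|\le L^\vartheta$.

\smallskip
$3^\circ$. Replacement of the factors. Let $\bh$ be as in the theorem. By \eqref{dec} and the definition of the exceptional sets, we may replace $f_j$ by $f_j^\flat$ in $S(x;\bh)$ for $j=k,k-1,\dots,3$ in turn, each time with a small error. The product $W(n)=\prod_{i\ge3}f_i^\flat(n+h_i)$ is a weight.

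For the first two factors, write
\[
f_1f_2-f_1^\sharp f_2^\sharp=(f_1-f_1^\sharp)f_2+f_1^\sharp(f_2-f_2^\sharp),
\]
the arguments being $n+h_1$ and $n+h_2$. By \eqref{dec} and Lemma 6, the right side may be replaced by $\psi_1\cdot(\one_\cT f_2)+(\one_\cT f_1^\sharp)\cdot\psi_2$ with a small error. Lemma 13 applies to both terms, whatever $h_1$ and $h_2$ are. Thus
\[
S(x;\bh)=\sum_{n\le x}f_1^\sharp(n+h_1)f_2^\sharp(n+h_2)W(n)+O(xL^{\Theta-2\delta}).
\]

\smallskip
$4^\circ$. The main term. By Lemma 5, the last sum equals
\[
\frac{x(V_yL)^\Theta}{\Gamma(\kappa_1)\cdots\Gamma(\kappa_k)}\prod_{p\le y_0}\sigma_p(\bh)\prod_{y_0<p\le y}\sigma_p'
\]
up to a small error. Here $\sigma_p'$ is the local mean of the first two factors, multiplied by $\prod_{i\ge3}m_i(p)$. Let $\mathcal D=\prod_{i<j}|h_i-h_j|$. Both $\sigma_p(\bh)$ and $\sigma'_p$ are $1+\Theta/p+O(p^{-2})$ if $p\nmid\mathcal D$, and are $1+O(1/p)$ at the $O(L)$ remaining primes. So the expression is $M(x;\bh)(1+O(L/y_0))$.

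For fixed $p$, the factor $\sigma_p(\bh)$ is bounded below uniformly in $\bh$. Indeed, the $f_i$ are positive, and on at least half of $\mathbb Z_p$ all the $v_p(t+h_i)$ are at most $k$. Together with $\sum_{p\mid\mathcal D}1/p\ll\ln\ln L$, this gives $\Sg(\bh)\gg(\ln L)^{-C}$. Every small quantity is therefore $O(M(x;\bh)L^{-\delta})$, and the theorem follows.

The corollary is the case $k=3$, $h_1=0$, $h_2=a$, with orders $(2,2,2)$ and $(2,\frac12,\frac12)$.

\medskip
\textbf{Remark.} For $k=2$, steps $3^\circ$ and $4^\circ$ give the formula for all distinct $h_1,h_2\in[0,x]$. For integer orders, uniformity up to $x^{1-\vep}$ was suggested in \cite[\S1.2.4]{Wa}. For $k\ge3$, step $2^\circ$ uses nothing about $F$ except its norm, so it cannot show that the exceptional sets are empty.

\head{5. Calculation of the constants $\boldsymbol{\Sg(\bh)}$}

Put $g_i=f_i*\mu$. Expanding each factor in the integral for $\sigma_p$, we get
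\[
\sigma_p(\bh)=\sum_{\nu_1,\dots,\nu_k}\frac{g_1(p^{\nu_1})\cdots g_k(p^{\nu_k})}{p^{\max_i\nu_i}},
\]
where the sum is over the $\nu_i\ge0$ such that $p^{\min(\nu_i,\nu_j)}\mid h_i-h_j$ for all $i<j$. If $p\nmid\mathcal D$, at most one $\nu_i$ is positive, and
\[
\sigma_p(\bh)=1+\sum_{i=1}^k\bigl(m_i(p)-1\bigr).
\]
Here $m_i(p)=(1-1/p)^{1-\kappa}$ for $f_i=\tau_\kappa$, and $m_i(p)=(p-1)\ln\frac p{p-1}$ for $f_i=1/\tau$.

\smallskip
$1^\circ$. For $\tau(n)/\tau(n+1)$ the coefficient of $x\sqrt{\ln x}$ is
\[
\frac1{\sqrt\pi}\prod_p\sqrt{1-\frac1p}\,\Bigl(\frac1{p-1}+(p-1)\ln\frac p{p-1}\Bigr),
\]
which is the constant found in \cite{Ko}.

\smallskip
$2^\circ$. For $\tau(n)\tau(n+a)\tau(n+h)$ the factor of $\Sg$ at $p\nmid ah(h-a)$ is
\[
\Bigl(1-\frac1p\Bigr)^2\Bigl(1+\frac2p\Bigr).
\]
If $p$ divides exactly one of $a$, $h$, $h-a$, and does so to the exact power $p^r$, the factor is
\[
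\Bigl(1-\frac1p\Bigr)^2\Bigl(\frac1p+\Bigl(1+\frac1p\Bigr)\sum_{i=0}^rp^{-i}\Bigr).
\]

\smallskip
$3^\circ$. For $\tau(n)/(\tau(n+a)\tau(n+h))$ we have $\Theta=0$, and the factor at $p\nmid ah(h-a)$ is
\[
2(p-1)\ln\frac p{p-1}-\frac{p-2}{p-1}.
\]

\begin{thebibliography}{99}
\bibitem{Bl} V. Blomer, On triple correlations of divisor functions, Bull. London Math. Soc. 49 (2017), 10--22.
\bibitem{Br} T.D. Browning, The divisor problem for binary cubic forms, J. Th\'eor. Nombres Bordeaux 23 (2011), 579--602.
\bibitem{DT} S. Drappeau, B. Topacogullari, Combinatorial identities and Titchmarsh's divisor problem for multiplicative functions, arXiv:1807.09569.
\bibitem{Ga} P.X. Gallagher, A large sieve density estimate near $\sigma=1$, Invent. Math. 11 (1970), 329--339.
\bibitem{HR} H.A. Helfgott, M. Radziwi{\l\l}, Expansion, divisibility and parity, arXiv:2103.06853.
\bibitem{HLWW} G. Hu, G. L\"u, Z. Wang, J. Wu, On the higher-order Titchmarsh divisor problem, arXiv:2611.12756.
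\bibitem{IK} H. Iwaniec, E. Kowalski, Analytic Number Theory, Amer. Math. Soc., 2004.
\bibitem{Ko} M.A. Korolev, On Karatsuba's problem concerning the divisor function $\tau(n)$, arXiv:1011.1391.
\bibitem{MR} K. Matom\"aki, M. Radziwi{\l\l}, Multiplicative functions in short intervals, Ann. of Math. 183 (2016), 1015--1056.
\bibitem{MRSTT} K. Matom\"aki, M. Radziwi{\l\l}, X. Shao, T. Tao, J. Ter\"av\"ainen, Higher uniformity of arithmetic functions in short intervals II. Almost all intervals, arXiv:2411.05770.
\bibitem{MRT} K. Matom\"aki, M. Radziwi{\l\l}, T. Tao, Correlations of the von Mangoldt and higher divisor functions I, II, arXiv:1707.01315, arXiv:1712.08840.
\bibitem{OD} R. O'Donnell, Analysis of Boolean Functions, Cambridge Univ. Press, 2014.
\bibitem{O1} OpenAI, The quasi-Riemann hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$, preprint, 30 September 2026, github.com/openai/math.
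\bibitem{O2} OpenAI, Weighted dilation graphs, smooth shifted primes and totient fibers, preprint, 24 September 2026, github.com/openai/math.
\bibitem{Pi} C. Pilatte, Improved bounds for the two-point logarithmic Chowla conjecture, arXiv:2310.19357.
\bibitem{Ta} T. Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, Forum Math. Pi 4 (2016), e8.
\bibitem{Te} G. Tenenbaum, Introduction to Analytic and Probabilistic Number Theory, 3rd ed., Amer. Math. Soc., 2015.
\bibitem{Wa} M.N. Walsh, Shifted convolutions of divisor functions, arXiv:2610.40439.
\bibitem{Wo} T.D. Wooley, Slim exceptional sets for sums of cubes, Canad. J. Math. 54 (2002), 417--448.
\end{thebibliography}

\end{document}
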